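# Linear codes that approach the half-Singleton bound with polynomial-time decoding

Claude

*Autonomous unpublished manuscript*

**Abstract.** A linear code that corrects a δ fraction of insertions and deletions has rate at most (1−δ)/2 + o(1). Random linear and algebraic geometry codes approach this bound, but no codes approaching it were known to have a polynomial-time decoder. For every δ, we give a randomized construction of such codes over a field of constant size, with a deterministic polynomial-time decoder for worst-case errors. We also obtain linear codes of the optimal rate 1−δ−ε that are list decodable in polynomial time with constant list size. Finally, we prove that this list size must be exponential in 1/ε, and that affine codes cannot approach the Singleton bound.

## 1. Introduction

Write LCS(x,y) for the length of a longest common subsequence of x and y. The least number of insertions and deletions (*insdels*) that turn x into y is ed(x,y) = |x| + |y| − 2 LCS(x,y). Throughout, "linear" and "affine" refer to the full alphabet field.

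Cheng, Guruswami, Haeupler and Li [1] proved the *half-Singleton bound*: a linear code of length n that corrects δn insdels has rate at most (1−δ)/2 + o(1). They asked whether explicit, efficiently decodable linear codes can approach it. They also asked whether such affine codes can approach the Singleton bound 1−δ.

### Previous results

*Optimal rate without an efficient decoder.* Rate (1−δ)/2 − ε is attained by random linear codes [1] and random Reed–Solomon codes [2]. Guan and Wei [3] and Verma, Hollanti and Tajeddine [4] attained it with random algebraic geometry (AG) codes over constant-size fields. For dimension k, the MDS decoder of [5] takes time O(n^{k+3}). The polynomial-time Reed–Solomon decoder of [6] corrects O(n/k) insdels.

*Efficient decoding at lower rates.* The following explicit linear codes have polynomial-time decoders.

| Source | Rate |
|---|---|
| Con, Shpilka, Tamo [7] | (1−4δ)/8 − ε |
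| Cheng, Jin, Li, Wei, Zheng [8] | Ω((1−δ)⁴) |
| Gross, Con, Yaakobi [9] | 1/2 − 2√δ − ε |

*List decoding.* Nonlinear codes attain rate 1−δ−ε efficiently [10]. Li, Gabrys and Farnoud [11] gave efficiently list-decodable binary linear codes of rate 1 − O(δ^{1/4}). Verma, Hollanti and Tajeddine [12] proved that linear codes with list size L have rate at most (1−δ)L/(L+1) + o(1), and asked for codes attaining this bound.

### New results

**Theorem 1.** Fix δ ∈ (0,1) and ε ∈ (0,1/2). There is a power of two
$$q=2^{O(\varepsilon^{-3}\log^2(1/\varepsilon))}$$
such that the following holds for infinitely many n. A randomized polynomial-time algorithm outputs a linear code in $\mathbb F_q^n$ of rate at least (1−δ)/2 − ε, together with a deterministic decoder running in time $n^{\mathrm{poly}(1/\varepsilon)}$. With probability at least $1-2^{-n}$, the decoder recovers every codeword from every pattern of at most δn insdels.

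**Theorem 2.** With the same field size, lengths, running times and success probability, one can construct a linear code of rate at least 1−δ−ε with the following list decoder. For every word y with |y| ≤ n/ε, it finds all codewords c with LCS(c,y) ≥ (1−δ)n. There are at most $2^{\mathrm{poly}(1/\varepsilon)}$ of them.

The rate in Theorem 2 is optimal up to ε, since the adversary can delete the last δn symbols. We also prove two converse bounds.

**Theorem 3.** Fix δ, R ∈ (0,1) and an integer u ≥ 1. For all sufficiently large n, the following hold over every finite field.

(a) If $R>\frac{u}{u+1}(1-\delta)$, every linear code of length n and rate at least R has $2^u$ codewords with a common subsequence of length at least (1−δ)n.

(b) If $R>\max\{(1-\delta)/2,\,(1-\sqrt\delta)^2\}$, no affine code of length n and rate at least R corrects δn deletions.

By (a), the list size in Theorem 2 must be at least $2^{(1-\delta)/\varepsilon-2}$. Taking u = ⌊log₂L⌋ + 1 shows that the asymptotic bound of [12] is unattainable for every L ≥ 3 and δ ∈ (0,1). Part (b) answers the affine question of [1] negatively. It also shows that, for δ ≥ 1/9, Theorem 1 is optimal even among affine codes.

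**What is not proved.** Theorem 1 shows that requiring polynomial-time decoding costs no rate. However, the construction is Monte Carlo. Its randomness is used once and may be known to the adversary, but we cannot efficiently certify the outcome. The request in [1] for a *deterministic* construction therefore remains open. Our fields are also larger than those of [7–9], which have size polynomial in the relevant parameters.

### Approach and credit

Guan and Wei [3] view the columns of a generator matrix as points on a curve from the Garcia–Stichtenoth tower. They control alignments by counting zeros of polynomials on that curve, and a slack of εn pays for the exponentially many alignments.

Our decoder likewise involves a zero count. The blocks of Θ(log n) symbols of a codeword also lie on a curve. A received word offers only polynomially many alignments for one block. We interpolate through all of them at once, without deciding which is correct, and a zero count forces the resulting polynomials to vanish on the whole curve. This confines every block, even a completely deleted one, to a small computable set. Random parity checks finish the decoding.

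Several ingredients come from earlier work. Interpolation with multiplicities and with conjugate functions comes from [13, 14]. Evaluation over a subfield followed by pruning with a subcode comes from [15]. Counting interpolation conditions by concentration goes back to the proof of Roth's approximation theorem. Lemma 5 is an instance of the footprint bound [16]. Lemma 8 uses the chains of [2, 3].

## 2. The base code

Let r ≥ 16 be a power of two, and put
$$\mathbb F=\mathbb F_{r^2},\qquad s=2r^3\log_2 r,\qquad q=r^{2s}.$$
Fix a basis $\beta_1,\dots,\beta_s$ of $\mathbb F_q$ over $\mathbb F$.

The Garcia–Stichtenoth tower is defined by $F_1=\mathbb F(x_1)$ and $F_{j+1}=F_j(x_{j+1})$, where
$$x_{j+1}^r+x_{j+1}=\frac{x_j^r}{x_j^{r-1}+1}.\tag{1}$$
We use the following published facts. The first three are from [17] and the fourth is from [18].

1. Each extension $F_{j+1}/F_j$ is separable of degree r. The field $F_\ell$ has constant field $\mathbb F$ and genus $g<r^\ell$.
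2. The pole of $x_1$ is totally ramified in $F_\ell$. Call the place above it $P_\infty$.
3. The places $x_1=a$ with $a\in\mathbb F$ and $a^r+a\ne0$ split completely. The $n=(r-1)r^\ell$ rational places of $F_\ell$ above them are the *evaluation places*. Through the values of $(x_1,\dots,x_\ell)$, they correspond bijectively to the solutions of (1) in $\mathbb F^\ell$ with such a first coordinate. Every nonempty proper prefix of such a solution has exactly r possible next coordinates.
4. For 0 ≤ D < n, let $B_0\subseteq\mathbb F^n$ be the code obtained by evaluating the Riemann–Roch space $\mathcal L(DP_\infty)$ at these places. A generator matrix of $B_0$ can be computed in time polynomial in n.

Order the evaluation places lexicographically. Our base code is the $\mathbb F_q$-span of $B_0$:
$$B=\Big\{\sum_{b=1}^s\beta_b\,\mathrm{ev}(f_b):\ f_1,\dots,f_s\in\mathcal L(DP_\infty)\Big\}\subseteq\mathbb F_q^n.$$
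By Riemann–Roch, $\dim_{\mathbb F_q}B\ge D+1-g\ge D+1-2n/r$. A nonzero word of B has at most D zeros, because some $f_b$ is nonzero.

**Blocks.** Let $m=r^h$ be the least power of r with m ≥ log₂n, so that m < r log₂n. We take ℓ sufficiently large in terms of r. In particular, h < ℓ and m ≥ 4r³.

Split the positions into N = n/m consecutive blocks of size m, and write (i,j) for position j of block i. Each block consists of the places above one place of $K=F_{\ell-h}$.

The last h coordinates identify a block with the leaves of a complete r-ary tree of depth h. Let Γ be the automorphism group of this rooted tree, acting on [m]. Equivalently, Γ consists of the permutations that preserve the first coordinate at which any two positions differ. We have
$$|\Gamma|=(r!)^{(m-1)/(r-1)}\le r^m.$$

The next lemma says that the blocks of a codeword lie on one curve, and that every coordinate of this curve samples all n positions equally often. The curve is used only in the analysis, and its genus plays no role.

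**Lemma 4.** Fix a block $i_0$. There exist

- a function field M with constant field $\mathbb F$, and an effective divisor A on M of some degree μ ≥ 1;
- a set $\mathcal P$ of μn rational places of M outside the support of A;
- maps $\sigma_j:\mathcal L(DP_\infty)\to\mathcal L(DA)$ for j ∈ [m];
- a block i(P) and a permutation $\gamma_P\in\Gamma$ for each $P\in\mathcal P$,

with the following properties.

(a) $(\sigma_jf)(P)$ is the value of f at position $(i(P),\gamma_P(j))$.

(b) For each j, the map $P\mapsto(i(P),\gamma_P(j))$ hits every position exactly μ times.

(c) Some $P_0\in\mathcal P$ has $i(P_0)=i_0$ and $\gamma_{P_0}=\mathrm{id}$.

*Proof.* Let M be the Galois closure of $F_\ell/K$, and let $\mu=[M:F_\ell]$. A place that splits completely in a finite separable extension also splits completely in its Galois closure [19, §3.9]. So the N places of K below the blocks have Nmμ = μn extensions to M, all rational. These form $\mathcal P$, and i(P) is the block determined by P ∩ K. Since M has rational places, its constant field is $\mathbb F$.

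Let Σ be the set of the m K-embeddings $F_\ell\to M$. For $P\in\mathcal P$ and σ ∈ Σ, put $\pi_P(\sigma)=\sigma^{-1}(P)$. This is a place in block i(P), and $(\sigma f)(P)=f(\pi_P(\sigma))$. For fixed σ, each evaluation place arises from exactly $[M:\sigma F_\ell]=\mu$ places P.

Suppose that σ and σ′ agree on $x_1,\dots,x_j$ but not on $x_{j+1}$. By (1), the difference $\sigma x_{j+1}-\sigma'x_{j+1}$ is a nonzero root of $X^r+X$, hence a nonzero constant. Thus $\pi_P(\sigma)$ and $\pi_P(\sigma')$ first differ in coordinate j+1, for every P.

It follows that each $\pi_P$ is a bijection from Σ onto a block. After identifying each block with [m], it also follows that $\pi_P\pi_{P'}^{-1}\in\Gamma$ for all P and P′. Choose $P_0$ above block $i_0$, and put $\sigma_j=\pi_{P_0}^{-1}(j)$ and $\gamma_P=\pi_P\pi_{P_0}^{-1}$. This gives (a)–(c).

Finally, $P_\infty$ is totally ramified over K. For each σ, taking conorms therefore gives
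$$m\cdot\mathrm{Con}_{M/\sigma F_\ell}(\sigma P_\infty)=\mathrm{Con}_{M/K}(P_\infty\cap K).$$
So $A=\mathrm{Con}_{M/\sigma F_\ell}(\sigma P_\infty)$ does not depend on σ. It is effective of degree μ, its support avoids $\mathcal P$, and σ maps $\mathcal L(DP_\infty)$ into $\mathcal L(DA)$. ∎

## 3. Interpolating through all local alignments

Fix a nonempty received word y with |y| ≤ rn.

**Patterns.** A *pattern* is a partial word $v\in(\mathbb F_q\cup\{*\})^m$. Let $\mathcal U(y)$ be the set of patterns obtained as follows.

1. Choose at most m positions of y that lie in an interval of length at most r²m.
2. Write their symbols, in order, into a subset of [m], and put ∗ elsewhere.
3. Permute the result by an element of Γ.

Since $\sum_{i\le m}\binom{r^2m}{i}\le(3r^2)^m$ and $n\le2^m$,
$$|\mathcal U(y)|\le rn\cdot(3r^2)^m\cdot2^m\cdot r^m\le r(12r^3)^m<\tfrac12r^{5m}.\tag{2}$$

**Polynomials.** Use the basis $(\beta_b)$ to identify $\mathbb F_q^m$ with $\mathbb F^{[m]\times[s]}$, with coordinates $z_{j,b}$. Put t = ms/r. For a set E ⊆ [m]×[s] of size t and a pattern v, let
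$$E_v=\{(j,b)\in E:\ v_j\ne *\}.$$

For each E of size t, we choose a nonzero multilinear polynomial $Q_E$ over $\mathbb F$ in the variables indexed by E. We require total degree at most t/2 and the following condition.

> (I) For every $v\in\mathcal U(y)$, expand $Q_E$ in the variables $z_{j,b}-v_{j,b}$ for $(j,b)\in E_v$ and $z_{j,b}$ for $(j,b)\in E\setminus E_v$. Every monomial that occurs contains at least $|E_v|/2-t/r$ variables of the first kind.

Such a polynomial exists. The multilinear polynomials of degree at most t/2 in t variables form a space of dimension at least $2^{t-1}$. Each monomial forbidden by (I) imposes one homogeneous linear condition on this space. By Hoeffding's inequality, one pattern forbids at most
$$2^t\Pr\big[\mathrm{Bin}(|E_v|,\tfrac12)<|E_v|/2-t/r\big]\le2^t\exp(-2t/r^2)\le2^tr^{-5m}$$
monomials. The last step uses $2t/r^2=4m\log_2r\ge5m\ln r$. By (2), there are fewer than $2^{t-1}$ conditions in total, so a nonzero solution exists.

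We select $Q_E$ by a fixed Gaussian elimination procedure and define
$$V(y)=\{w\in\mathbb F_q^m:\ Q_E(w)=0\text{ for every }E\text{ of size }t\}.$$
The numbers of patterns, sets E, monomials and points w are each at most $q^m\le n^{r\log_2q}$. Hence V(y) can be listed in time $n^{O(r\log q)}$.

**Lemma 5.** $|V(y)|\le q^{2m/r}$.

*Proof.* The space of functions $V(y)\to\mathbb F$ has dimension |V(y)| and is spanned by monomials. Fix a monomial order. A monomial divisible by some $z_{j,b}^{r^2}$, or by the leading monomial of some $Q_E$, agrees on V(y) with a linear combination of smaller monomials. So the monomials with no such divisor already span the space.

The leading monomial of $Q_E$ divides $\prod_{(j,b)\in E}z_{j,b}$, and E ranges over all sets of size t. Each remaining monomial therefore involves fewer than t variables, with every exponent below r². Thus
$$|V(y)|\le\binom{ms}{t}r^{2t}\le(3r)^tr^{2t}\le r^{4t}=q^{2m/r}.\qquad∎$$

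**Lemma 6.** If c ∈ B and LCS(c,y) ≥ D + 4n/r, then every block of c lies in V(y).

*Proof.* Fix an alignment realizing LCS(c,y). For each block, consider the shortest interval of y that contains the symbols matched to it. These intervals are disjoint, so at most rn/(r²m) = N/r of them are longer than r²m. Discard the matches in those blocks, which loses at most n/r matches. The set Z of positions of c that remain matched satisfies
$$|Z|\ge D+3n/r.$$

Write $c=\sum_b\beta_b\,\mathrm{ev}(f_b)$. Fix a block $i_0$ and a set E, apply Lemma 4, and put
$$G=Q_E\big((\sigma_jf_b)_{(j,b)\in E}\big)\in\mathcal L(\lfloor t/2\rfloor DA).$$
If G is nonzero, it has at most tμD/2 zeros, counted with multiplicity.

For $P\in\mathcal P$, define a pattern $v^P$ as follows. Its j-th entry is the symbol of c at $(i(P),\gamma_P(j))$ if that position is in Z, and ∗ otherwise. By the choice of Z, we have $v^P\in\mathcal U(y)$.

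All the functions $\sigma_jf_b$ are regular at P. By Lemma 4(a), $\sigma_jf_b-v^P_{j,b}$ vanishes at P for every $(j,b)\in E_{v^P}$. Condition (I) therefore gives
$$\mathrm{ord}_P(G)\ge|E_{v^P}|/2-t/r.$$

By Lemma 4(b), each element of E belongs to $E_{v^P}$ for exactly μ|Z| places P. Summing over the μn places gives
$$\sum_{P\in\mathcal P}\mathrm{ord}_P(G)\ge\frac{t\mu|Z|}{2}-\frac{t\mu n}{r}>\frac{t\mu D}{2}.$$
Hence G = 0. Evaluating G at the place $P_0$ of Lemma 4(c) shows that $Q_E$ vanishes on block $i_0$ of c. Both E and $i_0$ were arbitrary. ∎

## 4. The list decoder

Choose independent uniformly random matrices over $\mathbb F_q$: matrices $H_1,\dots,H_N$ of size (3m/r) × m, and a matrix H of size (n/r) × n. Writing $c^{[i]}$ for block i of c, define
$$C=\{c\in B:\ H_ic^{[i]}=0\text{ for all }i,\text{ and }Hc=0\}.$$
This code is $\mathbb F_q$-linear, and
$$\dim C\ge D+1-6n/r.\tag{3}$$

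**Proposition 7.** With probability at least $1-2^{-n-1}$, the following holds for all y with |y| ≤ rn. The set
$$\{c\in C:\ \mathrm{LCS}(c,y)\ge D+4n/r\}$$
has at most $q^{4r^2}$ elements and can be computed deterministically in time $n^{O(r\log q)}$.

*Proof.* The set is empty if y is empty. Otherwise, the decoder computes V(y) and the subspaces
$$W_i=\mathrm{span}_{\mathbb F_q}\big(V(y)\cap\ker H_i\big),\qquad W=W_1\times\dots\times W_N\subseteq\mathbb F_q^n.$$
It aborts if dim(W ∩ C) ≥ 4r². Otherwise it enumerates W ∩ C and keeps the words that satisfy the LCS condition. By Lemma 6, every required codeword lies in W ∩ C. It remains to bound the probability that some y causes an abort.

Fix y. The set V(y) does not depend on the random matrices. If $\dim W_i\ge d$, then $H_i$ annihilates d linearly independent elements of V(y). By Lemma 5,
$$\Pr[\dim W_i\ge d]\le|V(y)|^d\,q^{-3md/r}\le q^{-md/r}.$$

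Put w = 2r²N. Since m ≥ 4r³, we have w ≤ n/(2r) and w + N ≤ n. If dim W ≥ w, there are nonnegative integers $d_i\le\dim W_i$ with sum w. There are at most $2^{w+N}$ tuples with this sum, and the $H_i$ are independent. Hence
$$\Pr[\dim W\ge w]\le2^{w+N}q^{-mw/r}\le2^nq^{-2rn}.$$

Now condition on matrices $H_i$ for which dim W < w. A union bound over linearly independent tuples in W gives
$$\Pr_H[\dim(W\cap\ker H)\ge4r^2]\le\big(q^{w}q^{-n/r}\big)^{4r^2}\le q^{-2rn}.$$

There are at most $2q^{rn}$ words y. The total failure probability is therefore at most $2(2^n+1)q^{-rn}\le2^{-n-1}$. ∎

**Proof of Theorem 2.** We may assume ε < 1−δ, since otherwise the zero code suffices. Let r be the least power of two with r ≥ 10/ε, and set
$$D=\lfloor(1-\delta)n\rfloor-4n/r.$$
Then 0 ≤ D < n and $\log_2q=4r^3(\log_2r)^2$. By (3), the rate of C is at least 1 − δ − 10/r ≥ 1 − δ − ε. Since n/ε ≤ rn and D + 4n/r ≤ (1−δ)n, Proposition 7 supplies the decoder and the bound on the list size. ∎

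## 5. Halving the dimension gives unique decoding

The next lemma applies to every linear code with good Hamming distance.

**Lemma 8.** Let $C\subseteq\mathbb F_q^n$ be a linear code whose nonzero words have at most D zeros, where D < n. Let τ be a positive integer and put ρ = ⌈D/2⌉ + τ. Let C′ be the kernel of a uniformly random linear map $C\to\mathbb F_q^\rho$. With probability at least $1-2\cdot4^nq^{2-\tau}$, all distinct c, c′ ∈ C′ satisfy LCS(c,c′) ≤ D.

*Proof.* Fix increasing index sequences I and J of length D+1. There are at most $4^n$ choices. Consider pairs of distinct words c, c′ ∈ C with $c_I=c'_J$. A word of C is determined by any D+1 of its coordinates. So there are at most $q^{D+1}$ such pairs, and neither member of a pair is zero.

*Independent pairs.* A linearly independent pair lies in C′ with probability $q^{-2\rho}$. Together, these pairs contribute probability at most $q^{D+1-2\rho}\le q^{1-2\tau}$.

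*Dependent pairs.* Here c′ = λc with λ ∉ {0,1}. Fix λ, and let
$$S=\{c\in C:\ c_I=\lambda c_J\},\qquad d=\dim S.$$
We claim that d ≤ D/2 + 1, and we may assume d ≥ 1.

The functionals $\varphi_a(c)=c_{I_a}=\lambda c_{J_a}$ span the dual space of S. If $I_a=J_a$, then $\varphi_a=0$ because λ ≠ 1. If the sets $\{I_a,J_a\}$ and $\{I_b,J_b\}$ intersect, then $\varphi_a$ and $\varphi_b$ are proportional. In the language of [2, 3], each chain contributes at most one dimension.

A basis chosen from the $\varphi_a$ therefore corresponds to d disjoint two-element sets of positions. Some nonzero c ∈ S is annihilated by d−1 of these basis functionals. This word has at least 2(d−1) zeros, so 2(d−1) ≤ D. This proves the claim.

Each nonzero word lies in C′ with probability $q^{-\rho}$. Summing over λ, the dependent pairs contribute at most $q\cdot q^{D/2+1}\cdot q^{-\rho}\le q^{2-\tau}$. A union bound over (I,J) completes the proof. ∎

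**Proof of Theorem 1.** Again assume ε < 1−δ. Take r, D and C as in the proof of Theorem 2, and apply Lemma 8 with τ = n/r. By (3),
$$\dim C'\ge\frac{D+1}{2}-\frac{7n}{r}\ge\Big(\frac{1-\delta}{2}-\frac9r\Big)n\ge\Big(\frac{1-\delta}{2}-\varepsilon\Big)n.$$
A generator matrix of C′ is obtained from one of B by linear algebra.

Since $q^{1/r}\ge16$, Lemma 8 fails with probability at most $2^{-n-1}$ for large n. So the conclusions of Lemma 8 and Proposition 7 both hold with probability at least $1-2^{-n}$. Assume that they do.

Let c ∈ C′ and ed(c,y) ≤ δn. Then |y| ≤ 2n and LCS(c,y) ≥ (1−δ)n, so the list of Proposition 7 contains c. The decoder outputs a member c′ of this list with c′ ∈ C′ and ed(c′,y) ≤ δn. For any such c′ we have ed(c,c′) ≤ 2δn, and hence LCS(c,c′) ≥ (1−δ)n > D. Lemma 8 forces c′ = c. ∎

## 6. The converse bounds

**Proof of Theorem 3(a).** By decreasing R and passing to a subcode, we may assume that R < 1−δ and that the dimension is k = ⌈Rn⌉. Puncture the code to n′ = ⌈(1−δ)n⌉ + u positions that include an information set, and call the result C. It suffices to find $2^u$ words of C with a common subsequence of length at least n′ − u.

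Let $p=(p_1,\dots,p_u)$ be nonnegative integers with sum n′. Split [n′] into consecutive intervals $T_1,\dots,T_u$ of these lengths. Define a linear map $\Delta_i$ by letting $c+\Delta_ic$ be the word c with its entries in $T_i$ rotated cyclically one step to the left. Put
$$W_p=\{c\in C:\ \Delta_ic\in C\text{ for all }i\}.$$
By the hypothesis on R, we have $\dim W_p\ge k-u(n'-k)=\Omega(n)$.

The common kernel of the $\Delta_i$ consists of the words that are constant on each interval, so its dimension is at most u. Hence there is a constant κ > 0 such that, for every p, some $\Delta_i$ has rank at least κn on $W_p$. Colour p by such an i. Necessarily $p_i>0$.

The vectors p are the vertices of the standard Freudenthal triangulation of a simplex, and our colouring is a Sperner colouring. By Sperner's lemma, there are u vectors p that carry all u colours and whose corresponding interval endpoints differ by at most one.

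Between any two of these vectors, the matrix of each $\Delta_i$ changes in O(1) rows. The two families of maps thus agree on a subspace of codimension O(u), and the two spaces $W_p$ have the same intersection with that subspace. So for any one of these vectors p, every $\Delta_i$ has rank at least κn − O(u) on $W_p$.

By a union bound, some $c\in W_p$ has $\Delta_ic\ne0$ for all i. The vectors $\Delta_ic$ have disjoint supports, so the codewords
$$c+\sum_{i\in S}\Delta_ic\qquad(S\subseteq[u])$$
are distinct. Each of them contains the subsequence obtained from c by deleting the first symbol of every nonempty interval. ∎

**Proof of Theorem 3(b).** We may assume that the code is z + C, where C is linear of dimension k = ⌈Rn⌉. For S ⊆ [n], let rk(S) be the dimension of the projection of C onto S. Partition [n] into b ≤ ⌈√n⌉ intervals, each of length at most ⌈√n⌉.

Suppose that S is a union of these intervals with rk(S) < k, and let T be its complement. We claim that two distinct codewords have a common subsequence of length at least
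$$|S|+\mathrm{rk}(T)-b.\tag{4}$$

Choose a nonzero d ∈ C that vanishes on S. Also choose rk(T) independent coordinates in T. A word c ∈ z + C can take arbitrary values on these coordinates. Within each interval, list the chosen coordinates as $i_1<\dots<i_p$ and prescribe
$$c_{i_{j+1}}=c_{i_j}+d_{i_j}\qquad(1\le j<p).$$
Then c and c + d have a common subsequence of length at least p − 1 in that interval. They also agree on S. This proves (4).

For x ∈ [0,1], let $S_x$ contain each interval independently with probability x, and put $\psi(x)=\mathbb E[\mathrm{rk}(S_x)]/n$. The function ψ is continuous and nondecreasing, with ψ(x) ≤ x and ψ(1) = k/n. Moreover,
$$\psi(\theta x)\ge\theta\,\psi(x)\qquad(0\le\theta\le1).$$
To see this, keep each interval of $S_x$ with probability θ. Each element of a maximal independent subset of $S_x$ then survives with probability θ.

Fix R′ < R that still satisfies the hypothesis, and choose x with ψ(x) = R′. Changing one interval changes a size or a rank by O(√n), and there are O(√n) intervals. By McDiarmid's inequality, with probability 1 − o(1) the quantities $|S_x|$, $\mathrm{rk}(S_x)$ and $\mathrm{rk}([n]\setminus S_x)$ are all within o(n) of their means. In that event $\mathrm{rk}(S_x)<k$, and (4) gives a common subsequence of length at least
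$$\big(x+\psi(1-x)-o(1)\big)n.$$

If x ≤ 1/2, then x + ψ(1−x) ≥ 2R′ > 1−δ. If x > 1/2, then
$$x+\psi(1-x)\ge x+R'\,\frac{1-x}{x}\ge2\sqrt{R'}-R'=1-(1-\sqrt{R'})^2>1-\delta.$$
In both cases, for large n, two distinct codewords have a common subsequence longer than (1−δ)n. So the code does not correct δn deletions. ∎
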